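\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf #1}}

\title{Filling space with congruent ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We construct a periodic packing of $\R^3$ with congruent ellipsoids of density
greater than $0.7816$; the highest density known before was $0.7707$.
We also prove that no such packing reaches density $0.935$, which settles the
question of A.~Bezdek and W.~Kuperberg whether these densities are bounded away
from $1$. Applied to coverings, the construction shows that every convex body,
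in any dimension, has a linear image whose congruent copies cover space with
density less than $e$.
\end{abstract}

\section{Introduction}

Let $K$ be a convex body in $\R^d$. We write $\delta(K)$ for the supremum of the
densities of packings of $\R^d$ with congruent copies of $K$, and $\vartheta(K)$
for the infimum of the densities of coverings with such copies. Densities are
measured in large cubes. If only translates of $K$ are admitted, we write
$\delta_T(K)$ and $\vartheta_T(K)$. The last two numbers do not change when $K$
is replaced by a linear image, but the first two may.

Every ellipse in the plane has $\delta=\delta_T=\pi/\sqrt{12}$, by a theorem of
L.~Fejes T\'oth~\cite{LFT}. Every ellipsoid in $\R^3$ has
$\delta_T=\pi/\sqrt{18}=0.7404\ldots$, by Hales~\cite{Hales}, but here rotations
help. Bezdek and Kuperberg~\cite{BK91} obtained denser packings by putting long
ellipsoids into the tunnels of a ball packing and then making all the bodies
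congruent by a linear map. Refinements by G.~Kuperberg and by Wills~\cite{Wills}
led to density $0.7585$. In 2004, Donev, Stillinger, Chaikin and
Torquato~\cite{DSCT} found a layered packing of density $0.7707$, and this has
remained the record. In their survey~\cite{BK10}, Bezdek and Kuperberg ask
whether there is any upper bound below $1$, or whether ellipsoids with large axis
ratios can pack with density as close to $1$ as desired.

Eccentric bodies can indeed fill space very well. K.~Kuperberg, W.~Kuperberg,
Matou\v sek and Valtr~\cite{KKMV} constructed, for every $\eps>0$, a periodic
packing of the plane with ellipses whose $(1+\eps)$-enlargements cover the plane.
They place a pattern in a triangle, cut what is left into triangles, and repeat
an affine image of the pattern in each of them, so that the gaps are used up by
bodies that become thinner while staying long. Their ellipses have many different
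shapes and sizes. We show that a recursion of this kind can be carried out with
{\em congruent\/} bodies. Together with a twisted starting pattern, it gives a
new record:

\begin{theorem}\label{t:pack}
For all sufficiently large $t$, there is a periodic packing of $\R^3$ with
congruent ellipsoids with semiaxes $1,t,t^2$ whose density exceeds $0.7816$.
\end{theorem}

However, no construction can bring the density close to $1$. This answers the
question of Bezdek and Kuperberg:

\begin{theorem}\label{t:upper}
Every ellipsoid $E\subset\R^3$ satisfies $\delta(E)\le 1/1.07<0.935$.
\end{theorem}

For coverings, the recursion gives a bound independent of the dimension:

\begin{theorem}\label{t:cover}
Every convex body in $\R^d$, $d\ge2$, has a linear image $K'$ with
$\vartheta(K')<e$. In every dimension there is an ellipsoid $E$ with
$\vartheta(E)<\sqrt{\pi e/2}=2.066\ldots$
\end{theorem}

\heading{Remarks. }
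We do not determine the supremum of $\delta(E)$ in $\R^3$, and we make no attempt
to estimate the axis ratios needed in Theorems~\ref{t:pack} and~\ref{t:cover}.
The proof of Theorem~\ref{t:upper} does not use the recursion. It rests on plane
sections and on a lemma of Fejes T\'oth. The theorem implies that the
$(1+\eps)$-enlargement of a packing with congruent ellipsoids cannot cover $\R^3$
for $\eps\le0.022$, so the result of~\cite{KKMV} has no analogue for such
packings.

The closest predecessor of Theorem~\ref{t:cover} is due to G.~Fejes T\'oth and
W.~Kuperberg~\cite{FTK}: for $d\ge3$, every strictly convex body has an affine
image with a covering thinner than all its lattice coverings. For translates,
Rogers~\cite{Rogers} proved that $\vartheta_T(K)=O(d\ln d)$ for all $K$.
Ellipsoids have $\vartheta_T\ge cd$ by Coxeter, Few and Rogers~\cite{CFR}, and a
recent preprint~\cite{OAI} gives, for all large $d$, centrally symmetric bodies
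with $\vartheta_T\ge cd\ln d$. Here $c>0$ is an absolute constant. Combined with
that preprint and Rogers' bound, Theorem~\ref{t:cover} shows that the largest
possible ratio $\vartheta_T(K)/\vartheta(K)$ in $\R^d$ has order exactly
$d\ln d$.

\section{Filling channels}

In this section $K\subset\R^d$, $d\ge2$, is a fixed convex body with the origin
in its interior. By a {\em shear\/} we mean a linear map whose matrix is upper
triangular with ones on the diagonal. Shears form a group and preserve volume.
A {\em sheared copy\/} of $K$ is a set $nK+x$, where $n$ is a shear and
$x\in\R^d$.

A {\em packing block\/} is a parallelepiped $\Pi$ together with finitely many
sheared copies of $K$ that lie in $\Pi$ and have disjoint interiors. A
{\em covering block\/} is a parallelepiped $\Pi$ together with finitely many
sheared copies of $K$ that cover it. The {\em density\/} of a block is the sum of
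the volumes of its bodies divided by $\vol\Pi$. Let $\delta^*(K)$ be the supremum
of the densities of packing blocks, and let $\vartheta^*(K)$ be the infimum of
the densities of covering blocks. Both numbers are finite.

We shall use the following observation twice. Given $\eps\in(0,1)$, every linear
map $g$ sufficiently close to the identity $I$ satisfies
\begin{equation}\label{e:near}
(1-\eps)K\subseteq gK\subseteq(1+\eps)K .
\end{equation}

First we show that sheared copies are as good as congruent ones. Put
$D_t=\diag(t,t^2,\ldots,t^d)$.

\begin{lemma}\label{l:cong}
Let $0<\rho_1<\delta^*(K)$ and $\rho_2>\vartheta^*(K)$. For all sufficiently
large $t$, there is a periodic packing of $\R^d$ with congruent copies of $D_tK$
of density greater than $\rho_1$, and a periodic covering with such copies of
density less than $\rho_2$.
\end{lemma}

\heading{Proof. }
Let $n$ be a shear and write $D=D_t$. We have $n=\exp X$ with $X$ strictly upper
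triangular. The matrix $Y=DXD^{-1}-D^{-1}X^{\top}D$ is skew-symmetric, so
$R=\exp Y$ is a rotation. Moreover,
$$
D^{-1}RD=\exp\bigl(X-D^{-2}X^{\top}D^{2}\bigr).
$$
The entries of $D^{-2}X^{\top}D^2$ below the diagonal are $t^{2(i-j)}X_{ij}$ with
$i<j$, and its other entries vanish. Hence $D^{-1}RD\to n$ as $t\to\infty$.

Now take a packing block of density greater than $\rho_1$, or a covering block of
density less than $\rho_2$, with bodies $n_iK+x_i$. Let $R_i$ be the rotation
constructed from $n_i$, and put $K_i=D^{-1}R_iDK$. Fix a small $\eps>0$. Since
there are finitely many bodies, (\ref{e:near}) gives
$$
(1-\eps)K_i\subseteq n_iK\subseteq(1+\eps)K_i
$$
for all $i$ once $t$ is large. Replace $n_iK+x_i$ by $(1-\eps)K_i+x_i$ in the
packing case and by $(1+\eps)K_i+x_i$ in the covering case. Tile $\R^d$ by
lattice translates of the parallelepiped, carrying the bodies along, and apply
$(1\mp\eps)^{-1}D$. The result is a periodic packing or covering with translates
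of the bodies $R_iDK$. Its density is $(1\mp\eps)^d$ times that of the block, and
the lemma follows.
\medskip

Let $e_1$ be the first unit vector, and let $p\colon\R^d\to\R^{d-1}$ be the
projection deleting the first coordinate. We call $p(X)$ the {\em shadow\/} of a
set $X$. A {\em column\/} consists of $k$ sheared copies of $K$ and all their
translates by integer multiples of $\ell e_1$, where $\ell>0$. Its
{\em weight\/} is $\lambda=k\vol K/\ell$, the volume per unit length.

The next lemma says that a column has to pay only for its shadow, because the
channels between columns can be filled with the same pattern again. In
\cite{BK91,Wills} such channels receive strings of single ellipsoids. We
cut them into cells and put an affine image of a
whole block into each cell, a step that resembles the recursion in~\cite{KKMV}.

\begin{lemma}\label{l:channel}
Consider a column of weight $\lambda$.

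{\rm (a)} If the column is a packing and $S$ is the union of the shadows of its
bodies, then $\delta^*(K)\ge\lambda/\vol S$.

{\rm (b)} If the column covers $p^{-1}(S)$ for a convex body
$S\subset\R^{d-1}$, then $\vartheta^*(K)\le\lambda/\vol S$.
\end{lemma}

\heading{Proof. }
Choose a cube $Q\subset\R^{d-1}$ containing $S$ in its interior, and put
$q=\vol Q$ and $\sigma=\vol S/q$. Tile $\R^{d-1}$ by lattice translates of $Q$
and put the corresponding translate of the column over each of them. We call the
bodies of these columns {\em old}. They form a periodic arrangement of density
$\lambda/q$. The translates of $S$ form a closed periodic set $S'$ of density
$\sigma$.

Take any block, a packing block in case (a) and a covering block in case (b).
Let $\Pi$ be its parallelepiped and $\rho$ its density. We need a linear map that
makes the shadow of $\Pi$ small and is nearly a shear. Let $J$ be the matrix with
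ones just above the diagonal and zeros elsewhere. For $\eta>0$ put
$$
m=(I+\eta^{-1}J)^{-1},\qquad h=I+\eta J^{\top},\qquad T=hm .
$$
Then $m$ is a shear, $\det h=\det T=1$, and $h\to I$ as $\eta\to0$. If $y=mx$,
then $x_{i-1}=y_{i-1}+\eta^{-1}y_i$ for $2\le i\le d$, and therefore
$(hy)_i=y_i+\eta y_{i-1}=\eta x_{i-1}$. In other words,
\begin{equation}\label{e:thin}
p(Tx)=\eta\,(x_1,\ldots,x_{d-1}).
\end{equation}
Tile $\R^d$ by lattice translates of $T\Pi$, which we call {\em cells}. By
(\ref{e:thin}), the shadow of a cell has diameter at most $r=\eta\diam\Pi$. To
{\em fill\/} a cell means to add the corresponding translate of the $T$-image of
our block. The bodies added in this way are called {\em new}.

Fix $\eps\in(0,1)$. In case (a), we fill all cells whose shadows miss $S'$. The
old and new bodies together form a packing. The filled cells contain every point
whose shadow has distance greater than $r$ from $S'$. Since $S$ is compact, the
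density of the $r$-neighborhood of $S'$ tends to $\sigma$ as $\eta\to0$. So if we
first choose $\eta$ small enough and then a cube $C\subset\R^d$ large enough, the
bodies contained in $C$ have total volume at least
$$
\bigl(\lambda/q+(1-\sigma)\rho-\eps\bigr)\vol C .
$$

In case (b), we fill all cells whose shadows are not contained in $S'$. The old
and new bodies together cover $\R^d$. The shadows of the filled cells lie in the
$r$-neighborhood of the complement of $S'$. Since the boundary of $S$ has measure
zero, the density of this neighborhood tends to $1-\sigma$ as $\eta\to0$. So for
small $\eta$ and then a large cube $C$, the bodies meeting $C$ have total volume
at most
$$
\bigl(\lambda/q+(1-\sigma)\rho+\eps\bigr)\vol C .
$$

In both cases, keep only the finitely many bodies just counted, and apply
$h^{-1}$ to them and to $C$. A new body is a translate of $hmnK$ with $n$ a
shear, so it becomes a translate of $mnK$, which is a sheared copy of $K$. An old
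body is a translate of $nK$, where $n$ belongs to a finite set of shears that
does not depend on $\eta$. It becomes a translate of $ngK$ with
$g=n^{-1}h^{-1}n$, and we may assume that $\eta$ was chosen so small that all
these maps $g$ satisfy (\ref{e:near}). Thus every body now contains a sheared
copy of $(1-\eps)K$ and is contained in a sheared copy of $(1+\eps)K$. Replace it
by the former in case (a) and by the latter in case (b), and rescale the whole
picture. We obtain a block for $K$, and the density has been multiplied by
$(1\mp\eps)^d$.

Now let $\eps\to0$, and let $\rho$ tend to $\delta^*(K)$ in case (a) and to
$\vartheta^*(K)$ in case (b). We get, respectively,
$$
\delta^*(K)\ge\frac\lambda q+(1-\sigma)\,\delta^*(K)
\qquad\mbox{and}\qquad
\vartheta^*(K)\le\frac\lambda q+(1-\sigma)\,\vartheta^*(K).
$$
Since $q\sigma=\vol S$, the lemma is proved.

\heading{Remark. }
If $K$ is a cylinder $[-1,1]\times B$ over a convex base $B$, then a stack of
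translates of $K$ gives $\delta^*(K)=\vartheta^*(K)=1$. So elliptic cylinders,
unlike ellipsoids, do have packing densities arbitrarily close to $1$; compare
the cylinder packings in~\cite{BK91}.

\section{Twisted stacks of ellipsoids}

Now $K$ is the unit ball in $\R^3$. We write points as $(z,y)$ with $z\in\R$ and
$y\in\R^2$, so that the shadow of $(z,y)$ is $y$. Let $s>0$ be given by
$$
s^2=\frac{4+2\sqrt7}{3}=3.0971\ldots,
$$
which is a root of $3x^2-8x-4$. Consider the triangular lattice generated by
$v_1=(s,0)$ and $v_2=(s/2,s\sqrt3/2)$. Its determinant is $\Delta=s^2\sqrt3/2$.
For a lattice point $c=iv_1+jv_2$ define the affine function
$$
f_c(y)=\frac{\det(c,y)}{\Delta}+ij+i+j .
$$
The {\em stack\/} over $c$ consists of the ellipsoids
$$
\bigl\{(z,y):\ |y-c|^2+(z-f_c(y)-2k)^2\le1\bigr\},\qquad k\in\Z .
$$
They are sheared copies of $K$, and their common shadow is the unit disc centered
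at $c$. The line over a point $y$ of this disc meets the stack in intervals of
half-length $r_c(y)=\sqrt{1-|y-c|^2}\le1$ with centers in $f_c(y)+2\Z$. In
particular, each stack is a packing.

We claim that different stacks do not overlap. Two lattice points are either
{\em neighbors}, at distance $s$, or at distance at least $s\sqrt3>2$. In the
second case the shadows are disjoint. So let $c=iv_1+jv_2$ and
$c'=c+kv_1+lv_2$ be neighbors, and let $u$ be their midpoint. The integers $k,l$
are not both even. Since $\det(c'-c,u)=\det(c'-c,c)=(kj-li)\Delta$, we have
$$
f_{c'}(u)-f_c(u)=(kj-li)+(il+jk+kl+k+l)=2jk+(k+1)(l+1)-1,
$$
and this is an odd integer.

Let $y$ be a point of both shadows, and let $\tau$ be its distance from the line
$cc'$. Then $f_{c'}(y)-f_c(y)$ differs from that odd integer by
$|\det(c'-c,y-u)|/\Delta=b\tau$, where $b=s/\Delta=2/(s\sqrt3)$. Hence the sets
$f_c(y)+2\Z$ and $f_{c'}(y)+2\Z$ are at distance at least $1-b\tau$. Next,
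$$
|y-c|^2+|y-c'|^2=\frac{s^2}2+2|y-u|^2\ge\frac{s^2}{2}+2\tau^2,
$$
and so
$$
r_c(y)+r_{c'}(y)\le\sqrt{2r_c(y)^2+2r_{c'}(y)^2}\le2\sqrt{1-s^2/4-\tau^2}.
$$
By the Cauchy--Schwarz inequality and the choice of $s$,
$$
\bigl(r_c(y)+r_{c'}(y)+b\tau\bigr)^2\le\Bigl(1-\frac{s^2}4\Bigr)(4+b^2)
=\frac{(4-s^2)(3s^2+1)}{3s^2}=1 .
$$
Thus $r_c(y)+r_{c'}(y)\le1-b\tau$, and the intervals of the two stacks over $y$
have disjoint interiors. This proves the claim.

The $N^2$ stacks with $0\le i,j<N$ form a column with $\ell=2$ and weight
$2\pi N^2/3$. Let us compute the area of its shadow. No point lies in three of
the discs, since a triangle of mutual neighbors has circumradius $s/\sqrt3>1$.
There are $3N^2-O(N)$ pairs of neighbors, and the discs of each pair meet in a
lens of area $\alpha-\sin\alpha$, where
$$
\cos\alpha=\frac{s^2}2-1=\frac{\sqrt7-1}{3},\qquad
\alpha=0.990126\ldots,\qquad \alpha-\sin\alpha=0.154031\ldots
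$$
The shadow therefore has area $\bigl(\pi-3(\alpha-\sin\alpha)\bigr)N^2+O(N)$.
We apply Lemma~\ref{l:channel}(a) and let $N\to\infty$, obtaining
$$
\delta^*(K)\ge\frac{2\pi}{3\pi-9(\alpha-\sin\alpha)}=0.78163\ldots
$$
The semiaxes of $D_tK$ are proportional to $1,t,t^2$, so Lemma~\ref{l:cong}
completes the proof of Theorem~\ref{t:pack}.

\heading{Remark. }
Before the channels are filled, the stacks have density
$2\pi/(3\Delta)=0.7808\ldots$ They form an orbit of a discrete Heisenberg group
acting on $\R^3$ by affine maps. An arrangement of this kind, with almost the
same density, appears in Szirmai's work~\cite{Szirmai} on lattice packings of
geodesic balls in Nil geometry. Those balls are not ellipsoids.

\section{Plane sections of a packing}

We need the following result of L.~Fejes T\'oth~\cite{LFT}; see
also~\cite[Chapter~3]{PA}.

\smallskip
{\em If $N$ convex discs with disjoint interiors lie in a convex polygon $H$ with
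at most six sides, then they can be enclosed, one each, in convex polygons that
lie in $H$, have disjoint interiors, and have at most $6N$ sides in total.}
\smallskip

This does not prevent a packing of ellipses from being very dense, because a few
large ellipses can have many neighbors at the expense of many small ones. That is
what happens in~\cite{KKMV}. We show that the sections of congruent ellipsoids by
a random plane do not vary enough in area for this.

Let a cube $Q\subset\R^3$ contain $M\ge1$ congruent ellipsoids with disjoint
interiors, each of volume $V$ and mean width $w$. It suffices to prove that
$\vol Q\ge1.07\,MV$.

Consider a plane $P$. Let $N(P)$ be the number of ellipsoids whose interiors it
meets, let $a_1,\ldots,a_{N(P)}$ be the areas of their sections, and let $U(P)$
be the area of the uncovered part of $Q\cap P$. Put $F(P)=\sum_i a_i^{1/3}$.
Suppose that $N(P)>0$. The polygon $Q\cap P$ has at most six sides, so the
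sections lie in non-overlapping convex polygons inside it, with $n_i$ sides,
where $\sum_i n_i\le6N(P)$. Among the $n$-gons containing a circle, the
circumscribed regular one has the least area. By affine invariance, the $i$th
polygon has area at least
$$
a_i\,\frac{n_i}\pi\tan\frac\pi{n_i}\ \ge\ a_i+\frac{\pi^2a_i}{3n_i^2}.
$$
Hence $\sum_i a_i/n_i^2\le3U(P)/\pi^2$, and H\"older's inequality gives
$$
F(P)\le\Bigl(\sum_i\frac{a_i}{n_i^2}\Bigr)^{1/3}\Bigl(\sum_in_i\Bigr)^{2/3}
\le\Bigl(\frac{108}{\pi^2}\Bigr)^{1/3}U(P)^{1/3}N(P)^{2/3}.
$$
The resulting bound on $F(P)$ is trivial when $N(P)=0$.

We integrate over all planes $P=\{x:\langle x,\nu\rangle=t\}$ with respect to
$dP=dt\,d\nu$, where $d\nu$ is the uniform probability measure on the unit
sphere. We have $\int U\,dP=\vol Q-MV$ and $\int N\,dP=Mw$. A second application
of H\"older's inequality yields
\begin{equation}\label{e:above}
\Bigl(\int F\,dP\Bigr)^3\le\frac{108}{\pi^2}\,(\vol Q-MV)\,M^2w^2 .
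\end{equation}

It remains to estimate the left-hand side from below. Take one of the ellipsoids.
It is a translate of the image of the unit ball under a positive definite
symmetric matrix $A$. Its half-width in the direction $\nu$ is $h(\nu)=|A\nu|$,
and so $w=2\int|A\nu|\,d\nu$. The plane with normal $\nu$ at signed distance
$xh(\nu)$ from its center, $-1<x<1$, cuts it in an ellipse of area
$3V(1-x^2)/(4h(\nu))$. Therefore this ellipsoid contributes
\begin{equation}\label{e:one}
\Bigl(\frac{3V}4\Bigr)^{1/3}\gamma\int h(\nu)^{2/3}\,d\nu
\end{equation}
to $\int F\,dP$, where
$$
\gamma=\int_{-1}^1(1-x^2)^{1/3}\,dx
=\frac{\sqrt\pi\,\Gamma(4/3)}{\Gamma(11/6)}=1.6826\ldots
$$

For a fixed unit vector $z$ and a uniformly random unit vector $u$, the number
$\langle z,u\rangle$ is uniformly distributed in $[-1,1]$. Thus the mean of
$|\langle z,u\rangle|$ is $1/2$, and the mean of $|\langle z,u\rangle|^{2/3}$ is
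$3/5$. The first fact gives
$$
h(\nu)=2\int|\langle\nu,Au\rangle|\,du=w\int|\langle\nu,z_u\rangle|\,d\mu(u),
$$
where $z_u=Au/|Au|$ and $d\mu(u)=(2|Au|/w)\,du$ is a probability measure. By
Jensen's inequality,
$$
h(\nu)^{2/3}\ge w^{2/3}\int|\langle\nu,z_u\rangle|^{2/3}\,d\mu(u).
$$
Integrating over $\nu$ and using the second fact, we get
$\int h(\nu)^{2/3}\,d\nu\ge\frac35w^{2/3}$, whatever the shape of the ellipsoid.
Summing (\ref{e:one}) over the $M$ ellipsoids, we conclude that
$$
\Bigl(\int F\,dP\Bigr)^3\ge\frac{81}{500}\,\gamma^3M^3Vw^2 .
$$
When we compare this with (\ref{e:above}), the mean width cancels, and
$$
\vol Q-MV\ge\frac{3\pi^2\gamma^3}{2000}\,MV>0.07\,MV .
$$
This proves Theorem~\ref{t:upper}.

\section{Coverings with bounded density}

Let $K\subset\R^d$ be a convex body. Translating $K$ does not affect the claim,
so we may assume that the origin is an interior point. Let $L$ be the length of
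the longest chord of $K$ parallel to $e_1$. For $0\le t\le L$, let $S_t$ be the
set of points of $p(K)$ over which $K$ has a chord of length at least $t$, and
put $v(t)=\vol S_t$. The sets $S_t$ are compact and convex, and
$\vol K=\int_0^Lv(t)\,dt$. The chord length is a concave function on $p(K)$, so
the Brunn--Minkowski theorem shows that $\varphi=v^{1/(d-1)}$ is concave on
$[0,L]$. Being concave, nonincreasing and left-continuous, it is continuous.

The translates of $K$ by the multiples of $te_1$ form a column of weight
$\vol K/t$ that covers $p^{-1}(S_t)$. By Lemma~\ref{l:channel}(b),
\begin{equation}\label{e:cyl}
\vartheta^*(K)\le\frac{\vol K}{t\,v(t)}\qquad\mbox{whenever }\ t\,v(t)>0 .
\end{equation}
Choose $\ell\in(0,L]$ maximizing $t\,v(t)$. Then the concave function $\varphi$
lies below the convex function $\psi(t)=\varphi(\ell)(\ell/t)^{1/(d-1)}$, $t>0$,
and the two agree at $\ell$. Some line separates the region below the graph of
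$\varphi$ from the region above the graph of $\psi$. This line passes through
their common point, so it is the tangent to $\psi$ at $\ell$. Hence
$$
\varphi(t)\le\varphi(\ell)\,\frac{d\ell-t}{(d-1)\ell}\qquad(0\le t\le L).
$$
In particular $L\le d\ell$, and
$$
\vol K\le v(\ell)\int_0^{d\ell}\Bigl(\frac{d\ell-t}{(d-1)\ell}\Bigr)^{d-1}dt
=\Bigl(\frac d{d-1}\Bigr)^{d-1}\ell\,v(\ell)<e\,\ell\,v(\ell).
$$
So $\vartheta^*(K)<e$ by (\ref{e:cyl}).

If $K$ is the unit ball, we use (\ref{e:cyl}) with $t=2/\sqrt d$. Then $S_t$ is a
ball of radius $\sqrt{1-1/d}$. The ratio of the volumes of the unit balls in
$\R^d$ and $\R^{d-1}$ is $2W_d$, where $W_d=\int_0^{\pi/2}\cos^dx\,dx$. Since
$W_d^2<W_dW_{d-1}=\pi/(2d)$, we get
$$
\vartheta^*(K)\le W_d\sqrt d\,\Bigl(\frac d{d-1}\Bigr)^{(d-1)/2}
<\sqrt{\frac{\pi e}2}.
$$
Both assertions of Theorem~\ref{t:cover} now follow from Lemma~\ref{l:cong}.

\end{document}
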